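# Wall-Crossing Automorphisms of Vertex $F$-Algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** The complex oriented homology of a moduli stack is a vertex $F$-algebra. We attach an automorphism of this algebra to each category of semistable objects that has projective moduli spaces, a framing, and no Ext groups above degree two. The main theorem is that these automorphisms satisfy the Kontsevich–Soibelman factorization formula. No integer is inverted. We obtain wall-crossing formulas for virtual classes in complex bordism, in elliptic homology, and in ordinary homology with arbitrary coefficients. They apply to quivers with relations and to sheaves on curves, surfaces and Fano threefolds. Over $\mathbb Q$, the logarithms of the automorphisms are given by Joyce's enumerative invariants, which therefore satisfy integrality conditions and Frobenius congruences.

## 1 Introduction and results

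Joyce [J] defined invariants that count semistable objects of an abelian category. They lie in a Lie algebra built from the rational homology of the moduli stack, and he proved that their dependence on the stability condition is described by iterated Lie brackets. This Lie algebra comes from a vertex algebra.

Now let $E$ be a complex oriented homology theory with formal group law $F$. Gross and Upmeier [GU] showed that the $E$-homology of the moduli stack is a vertex $F$-algebra $V$ in the sense of Li [Li]. Upmeier [U] constructed a Lie bracket on $\mathfrak g=V/\sum_{n\geqslant1}\mathcal S^{(n)}(V)$ from the operators
$$\operatorname{ad}(u)=\operatorname{Res}^F_{z=0}Y(u,z)\,{\rm d}z .$$
He suggested that this bracket should govern a wall-crossing theory for $E$-valued invariants, which had not been developed.

This paper develops that theory. Over a $\mathbb Q$-algebra every formal group law is additive after a change of coordinate, so the essential question is the integral one. There are two obstacles. Joyce's invariants are defined by a recursion that divides by integers. Moreover, an integral formula that uses only Lie brackets cannot exist, even for the Kronecker quiver (Example 4.5). We overcome both by working with automorphisms of $V$, which contain the missing divided powers.

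Let $\mathcal D$ be a saturated dg category over $\mathbb C$ with moduli stack $\mathcal M_{\mathcal D}$, and let $V=E_*(\mathcal M_{\mathcal D})$. Our main result is the following theorem, proven in Section 4.

**Theorem.** *Every admissible subcategory $\mathcal B\subset\mathcal D$ (see Definition 3.3) determines an automorphism*
$$T_{\mathcal B}=\sum_\alpha q^\alpha T_\alpha,\qquad T_\alpha\colon V\to V,\qquad T_0=\operatorname{id},$$
*of the vertex $F$-algebra $V$, where $\alpha$ runs over the numerical classes of objects of $\mathcal B$. It is natural in $E$ and has the following properties.*

(a) *If all objects of $\mathcal B$ of class $\alpha$ are simple and their moduli space $M_\alpha$ has a universal family, then $T_\alpha=\operatorname{ad}[M_\alpha]^{\rm vir}$.*

(b) *Given a slope function on $\mathcal B$, let $\mathcal B_t$ be the category of semistable objects of slope $t$. Then $\mathcal B_t$ is admissible, and*
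$$T_{\mathcal B}=\prod_t T_{\mathcal B_t},$$
*with $t$ decreasing from left to right. In particular, the product does not depend on the slope function.*

(c) *If $E$ is rational, then $T_{\mathcal B}=\exp\sum_\alpha q^\alpha\operatorname{ad}(\varepsilon_\alpha)$ for canonical classes $\varepsilon_\alpha\in\mathfrak g$. For $E=H\mathbb Q$, these satisfy the recursion that defines Joyce's invariants.*

Here "automorphism" means that the formal series $T_{\mathcal B}$ fixes the vacuum, commutes with $\mathcal S(z)$, and satisfies
$$T_\alpha\bigl(Y(u,z)v\bigr)=\sum_{\beta+\gamma=\alpha}Y(T_\beta u,z)T_\gamma v .$$

Admissible categories include the modules over a finite-dimensional algebra of global dimension at most two. They also include the Gieseker semistable torsion-free sheaves with fixed reduced Hilbert polynomial on a curve, a surface or a Fano threefold. Strictly semistable objects and arbitrarily complicated walls are allowed.

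The theorem gives a formula with integer coefficients for the virtual classes themselves (Corollary 4.3). It appears to be new already for $E=H\mathbb Z$. In that case it says that the exponential of Joyce's invariants preserves integral homology, and it yields congruences between them (Corollary 4.6).

The closest earlier results are the rational formulas of Gross–Joyce–Tanaka [GJT] and Joyce [J], and their $K$-theoretic version due to Liu [Liu]. Karpov and Moreira [KM] obtain integer-valued $K$-theoretic invariants and wall-crossing formulas without using framings. Their method rests on the coherent cohomology of Artin stacks and is specific to $K$-theory. The shape of (b) goes back to Kontsevich and Soibelman [KS], and integral automorphisms of lattice vertex algebras were constructed by Borcherds [Bo]. We do not treat weak stability conditions, reduced classes or equivariant homology, all of which are covered rationally in [J].

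Like Mochizuki [Mo] and Joyce, we equip objects with full flags, so that every wall can be crossed with a master space in the sense of Thaddeus [Th]. We label the steps of the flags and discard all terms with a repeated label, much as square-zero variables are used in [GPS]. The virtual classes of flagged objects then define integral automorphisms. The new step is the removal of the flags. Joyce integrates the Euler class of the flag variety and divides by a factorial. We compare two independent flags instead, and deduce that the automorphism descends along the flag bundle. The proof does not use Joyce's theorem.

Section 2 reviews the vertex $F$-algebra of a moduli stack and proves an integral localization formula. Section 3 treats flagged objects. Section 4 constructs the automorphisms and proves the main theorem.

We use the following notation.

- $E$ is a homotopy commutative, complex oriented ring spectrum with coefficient ring $R$, formal group law $F$ and formal inverse $\iota$.
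- $e(-)$ is the Euler class, $L$ is the universal line bundle on $B\mathbb G_m$, and $z=e(L)$. The classes $t_n\in E_{2n}(B\mathbb G_m)$ are dual to the powers $z^n$.
- Stacks are over $\mathbb C$ and may be higher or derived. Their homology and topological $K$-theory are those of the topological realization [Bl].
- $\operatorname{Res}^F$ is the $F$-residue at $z=0$. By [U, Sections 3.7 and 3.8], it satisfies
$$\operatorname{Res}^Fz^{-1}=1,\qquad \operatorname{Res}^Ff(F(z,w))=\operatorname{Res}^Ff(z),\qquad \operatorname{Res}^Ff(\iota z)=-\operatorname{Res}^Ff(z),\tag{1.1}$$
where $f(F(z,w))$ is expanded in powers of $w$.

## 2 Background on moduli stacks

### 2.1 Linear stacks

Every homology class is carried by a finite complex. We may therefore cap with compatible systems of cohomology classes on finite complexes. Such a system is invertible if it is invertible at each point. For a $K$-theory class $\xi$ on a finite complex $A$, the Euler classes $e(L^{\pm1}\otimes\xi)$ are units of $E^*(A)(\!(z)\!)$, and they are multiplicative in $\xi$ [GU, Theorem 1.1].

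**Definition 2.1.** A *linear stack* is a commutative monoid $(\mathcal N,\oplus)$ in stacks with an action $\otimes$ of $B\mathbb G_m$, together with a class $\mathcal E\in K^0(\mathcal N\times\mathcal N)$. We require $\mathcal E$ to be additive in each variable and to satisfy
$$\mathcal E(L_1\otimes y_1,L_2\otimes y_2)=L_1^{-1}L_2\,\mathcal E(y_1,y_2).$$
Morphisms of linear stacks preserve $\oplus$, $\otimes$ and $\mathcal E$.

The main example is the Toën–Vaquié stack $\mathcal M_{\mathcal D}$ with $\mathcal E=R\mathrm{Hom}$. Its tangent complex at $a$ is $R\mathrm{Hom}(a,a)[1]$, see [TV].

For $f\colon A\times B\mathbb G_m\to\mathcal N$ and $c\in E_*(A)$, write $f_*c=\sum_nf_*(c\boxtimes t_n)z^n$. Extend this linearly to $c\in E_*(A)(\!(z)\!)$. Let $V=E_*(\mathcal N)$, with the class of the zero object as vacuum, and define
$$\mathcal S(z)u=(L\otimes y)_*u,\qquad Y(u,z)v=\bigl((L\otimes y_1)\oplus y_2\bigr)_*\bigl((u\boxtimes v)\cap\kappa_{12}(z)\bigr),$$
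where
$$\kappa_{12}(z)=e\bigl(L\otimes\mathcal E(y_2,y_1)\bigr)\,e\bigl(L^{-1}\otimes\mathcal E(y_1,y_2)\bigr).$$
This is the symmetrized construction of [GU]. For $E=H\mathbb Q$ it is Joyce's vertex algebra, including his signs. Since [GU] imposes a duality condition that we do not need, we recall the argument.

**Proposition 2.2.** *The module $V$ is a vertex $F$-algebra, with Koszul signs for odd classes. For even $u$, the operator $\operatorname{ad}(u)$ depends only on the image of $u$ in $\mathfrak g$. It kills the vacuum, commutes with $\mathcal S(w)$, and satisfies*
$$[\operatorname{ad}(u),Y(v,w)]=Y(\operatorname{ad}(u)v,w).$$

*Proof.* The class $\kappa$ is multiplicative in $y_1$ and in $y_2$, and $\kappa_{21}(\iota z)=\kappa_{12}(z)$. Twisting $y_1$ by a line bundle with Euler class $w$ replaces $z$ by $F(z,w)$. Twisting $y_2$ replaces it by $F(z,\iota w)$. These rules give the vacuum, translation and skew symmetry axioms. They also show that $Y(Y(u,z)v,w)x$ and $Y(u,F(z,w))Y(v,w)x$ are two expansions of the element
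$$\oplus_*\bigl(\mathcal S(F(z,w))\boxtimes\mathcal S(w)\boxtimes\operatorname{id}\bigr)\bigl((u\boxtimes v\boxtimes x)\cap\kappa_{12}(z)\,\kappa_{13}(F(z,w))\,\kappa_{23}(w)\bigr)$$
of $V[\![z,w]\!][z^{-1},w^{-1},F(z,w)^{-1}]$. This is weak associativity.

The remaining claims hold in every vertex $F$-algebra. The series $Y(u,z)\mathbb 1$ has no pole. Applying (1.1) to translation covariance shows that $\operatorname{ad}$ factors through $\mathfrak g$. Applying it to $Y(u,F(z,w))\mathcal S(w)=\mathcal S(w)Y(u,z)$ shows that $\operatorname{ad}(u)$ commutes with $\mathcal S(w)$. The commutator formula is the $F$-residue in $z_0$ and $z_1$ of the Jacobi identity in [U, Section 4.2]. ∎

Morphisms of linear stacks induce homomorphisms of vertex $F$-algebras. For $f\colon A\to\mathcal N$ and a line bundle $K$ on $A$, the Künneth formula gives
$$(K\otimes f)_*c=\sum_{n\geqslant0}\mathcal S^{(n)}f_*\bigl(c\cap e(K)^n\bigr).\tag{2.1}$$
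Hence $(K\otimes f)_*c$ and $f_*c$ agree in $\mathfrak g$. Note also that the cap product with a $B\mathbb G_m$-invariant class commutes with $\mathcal S(z)$, and so acts on $\mathfrak g$.

### 2.2 Semi-free localization

A projective scheme $M$ with a perfect obstruction theory has a virtual class in algebraic cobordism $\Omega_*(M)$, see [Sh, KP]. This applies to the truncation of a quasi-smooth derived scheme. We also write $[M]^{\rm vir}$ for the image of this class under $\Omega_*(M)\to MU_{2*}(M)\to E_{2*}(M)$.

We use the excision sequence for $\Omega_*$ from [LM] and the following facts from [KP, Section 4].

- Virtual classes are compatible with products and smooth pullbacks. Adding a vector bundle to the obstructions multiplies the virtual class by the Euler class of that bundle.
- A morphism with a relative perfect obstruction theory has a virtual pullback, which commutes with projective pushforward under base change. For a compatible triple of obstruction theories, it sends virtual class to virtual class.

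The usual localization theorem inverts the Euler classes of all nontrivial characters, and for $E=H\mathbb F_p$ some of these vanish. We need a version that inverts only $z$. Its proof adapts the argument of Chang–Kiem–Li [CKL, Section 3].

**Lemma 2.3.** *Let $\mathbb G_m$ act on a quasi-smooth derived scheme $\mathbb M$ whose truncation is projective and has a linearized ample line bundle. Suppose that the action is free outside the fixed locus $Z$, and that the virtual normal bundle $\nu$ of $Z$ has only the weights $\pm1$. Then, for every $f\colon[\mathbb M/\mathbb G_m]\to\mathcal N$, the series*
$$f_*\bigl([Z]^{\rm vir}\cap e(\nu)^{-1}\bigr)\in E_*(\mathcal N)(\!(z)\!)$$
*has no pole.*

*Proof.* Let $\mathbb M_k\to\mathbb P^k$ be the finite Borel construction, and let $i\colon Z_k=Z\times\mathbb P^k\to\mathbb M_k$ be the inclusion. Identify $E_*(X\times\mathbb P^k)$ with $E_*(X)[z]/(z^{k+1})$ by sending $c\boxtimes[\mathbb P^k]$ to $c$. Then $f$ and the projection to $\mathbb P^k$ induce a $z$-linear map
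$$f_*\colon E_*(\mathbb M_k)\to E_*(\mathcal N)[z]/(z^{k+1}).$$
On $Z_k$, it is the truncation of the map $f_*$ in the statement.

The algebraic space $(\mathbb M\setminus Z)/\mathbb G_m$ has a stratification with finitely many strata, say $N$, on each of which $L$ is trivial. By excision, $z^N$ annihilates $\Omega_*(\mathbb M_k\setminus Z_k)$ for all $k$. Hence
$$z^N[\mathbb M_k]^{\rm vir}=i_*c_k\qquad\text{for some }c_k\in\Omega_*(Z_k).$$

Since $Z$ is projective, we can write $\nu=[\nu_0\to\nu_1]$ with vector bundles $\nu_0,\nu_1$ of weights $\pm1$. Let $\mathbb E_Z$ be the obstruction theory of $Z_k$. That of $\mathbb M_k$ restricts to $\mathbb E_Z\oplus\nu^\vee$, and the second summand maps to zero in the cotangent complex of $Z_k$. Therefore the triangle
$$\mathbb E_Z\oplus\nu^\vee\longrightarrow\mathbb E_Z\oplus\nu_1^\vee[1]\longrightarrow\nu_0^\vee[1]$$
is a compatible triple for $i$. Its virtual pullback satisfies
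$$i^![\mathbb M_k]^{\rm vir}=e(\nu_1)[Z_k]^{\rm vir},\qquad i^!i_*=e(\nu_0).$$
It follows that $e(\nu_0)c_k=z^Ne(\nu_1)[Z_k]^{\rm vir}$.

Now pass to $E$-homology, and choose $N'$ such that $z^{N'}e(\nu_0)^{-1}\in E^*(Z)[\![z]\!]$. Multiplying by this series and applying $f_*$ gives the congruence of power series
$$z^{N+N'}f_*\bigl([Z]^{\rm vir}\cap e(\nu)^{-1}\bigr)\equiv z^{N+N'}f_*[\mathbb M_k]^{\rm vir}\pmod{z^{k+1}}.$$
Taking $k\geqslant N+N'$ proves the lemma. ∎

We also need the classical topological form of this formula. Let $\pi\colon X\to A$ be a bundle of compact complex manifolds over a finite complex. Suppose that the circle acts on the fibres, freely outside the fixed locus $\pi_Z\colon Z\to A$, which has normal bundle $\nu$. For a map $f$ from the Borel construction of $X$ to $\mathcal N$, the argument above, with topological Gysin maps, gives
$$f_*\pi^!c=f_*\bigl(\pi_Z^!c\cap e(\nu)^{-1}\bigr),\qquad c\in E_*(A)(\!(z)\!).\tag{2.2}$$

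## 3 Flags and simple wall-crossing

### 3.1 Flag stacks

A *framing* of a linear stack $\mathcal N$ is an additive $B\mathbb G_m$-equivariant morphism $W$ to the stack $\mathrm{Vect}$ of vector spaces. Fix a set of *labels* $\Lambda=\{1,\dots,n\}$. Let $\pi\colon\mathcal N^W\to\mathcal N$ classify pairs $x=(y,U_\bullet)$, where
$$0=U_0\subset U_1\subset\dots\subset U_n=W(y),$$
and put $G_i=U_i/U_{i-1}$. Over each component of $\mathcal N$, this is a finite disjoint union of partial flag bundles. The relative tangent bundle has class $\tau_\pi=\sum_{i<j}G_i^\vee G_j$. We make $\mathcal N^W$ a linear stack by setting
$$\mathcal E^W(x_1,x_2)=\mathcal E(y_1,y_2)-\sum_{i<j}G_i(x_1)^\vee G_j(x_2).$$

The components on which some $G_i$ has rank at least two span an ideal of $E_*(\mathcal N^W)$. Let $V^W$ be the quotient vertex $F$-algebra and $\mathfrak g^W$ its Lie algebra. Thus
$$V^W=\bigoplus_{I\subset\Lambda}E_*(\mathcal N^W_I),$$
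where $G_i$ is a line on $\mathcal N_I^W$ for $i\in I$ and is zero otherwise. The map $\pi_I\colon\mathcal N^W_I\to\mathcal N$ is the full flag bundle over the locus where $W$ has rank $|I|$. Products in which a label is repeated vanish.

**Proposition 3.1.** *The Gysin map $\pi^!=\sum_I\pi_I^!\colon V\to V^W$ is a homomorphism of vertex $F$-algebras.*

*Proof.* We prove this before passing to the quotient. The map preserves the vacuum, and it commutes with $\mathcal S(z)$ by base change.

Let $u$ and $v$ be carried by finite complexes $A_1$ and $A_2$. The pullback of $\mathcal N^W$ along $(L\otimes y_1)\oplus y_2$ is the Borel construction of the bundle of flags in $W(y_1)\oplus W(y_2)$ over $A_1\times A_2$, where the circle scales the first summand. Every element other than the identity fixes exactly the split flags. The fixed locus is therefore the product of the flag bundles over $A_1$ and $A_2$, and its normal bundle is
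$$\nu=\sum_{i<j}\bigl(L\,G_i(x_2)^\vee G_j(x_1)+L^{-1}G_i(x_1)^\vee G_j(x_2)\bigr).$$
By the definition of $\mathcal E^W$, we have
$$\kappa^W_{12}=\kappa_{12}\,e(\nu)^{-1}.\tag{3.1}$$
So (2.2), applied to $c=(u\boxtimes v)\cap\kappa_{12}$, reads $\pi^!Y(u,z)v=Y(\pi^!u,z)\pi^!v$. ∎

Given a second framing $W'$ with labels $\Lambda'$, we can iterate the construction to obtain $V^{W,W'}$. We write $\pi^!$ and $\pi'^!$ for the maps that add a flag in $W$ and in $W'$, respectively. They commute.

**Lemma 3.2 (descent).** *Restrict to the components of $\mathcal N$ on which $\operatorname{rk}W\leqslant|\Lambda|$ and $\operatorname{rk}W'\leqslant|\Lambda'|$. Then $\pi^!$ is injective. If $u\in V^W$ and $u'\in V^{W'}$ satisfy $\pi'^!u=\pi^!u'$, there is a unique $v\in V$ with $u=\pi^!v$ and $u'=\pi'^!v$. When $\mathbb Q\subset R$, the same holds for the Lie algebras.*

*Proof.* Work over one component, and let $I=\{i_1<\dots<i_d\}$ with $d=\operatorname{rk}W$. The class $\sigma_0=\prod_ke(G_{i_k}^\vee)^{d-k}$ has integral $1$ on each fibre of $\pi_I$. Hence its pushforward is invertible. Dividing $\sigma_0$ by this pushforward gives a class $\sigma$ such that $\pi_{I*}(-\cap\sigma)$ is a left inverse of $\pi_I^!$, compatibly with base change. This proves injectivity.

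Choose $I'$ and $\sigma'$ in the same way for $W'$, and put $v=\pi'_{I'*}(u'_{I'}\cap\sigma')$. For every $I$ we have $\pi'^!_{I'}u_I=\pi_I^!u'_{I'}$. Applying the left inverse of $\pi'^!_{I'}$ gives $u_I=\pi_I^!v$. Then $\pi^!u'=\pi^!\pi'^!v$, so $u'=\pi'^!v$.

If $\mathbb Q\subset R$, use $\sigma_0=e(\tau_\pi)$ instead, whose fibre integral is $d!$. This class is $B\mathbb G_m$-invariant, so the left inverse passes to the Lie algebras. ∎

### 3.2 Admissible categories

Let $\mathcal B$ be a full subcategory of the heart of a t-structure on $\mathcal D$, closed under kernels, cokernels and extensions. Let $C$ be the monoid of classes of its objects in the numerical Grothendieck group of $\mathcal D$. Call $\Delta\subset C$ *closed* if $\alpha,\beta\in C$ and $\alpha+\beta\in\Delta$ imply $\alpha,\beta\in\Delta$.

**Definition 3.3.** The category $\mathcal B$ is *admissible* if the following hold.

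1. Its objects form an open substack $\mathcal M_{\mathcal B}\subset\mathcal M_{\mathcal D}$. For each $\alpha$, the part $\mathcal M_\alpha$ of class $\alpha$ has finite type and affine diagonal, and its truncation has a projective good moduli space.
2. $\operatorname{Ext}^i(a,b)=0$ for all $a,b\in\mathcal B$ and $i>2$.
3. Only the zero object has class zero, and every $\alpha\in C$ lies in a finite closed subset.
4. For every finite closed $\Delta$ there is $P\in\mathcal D$ such that $R\mathrm{Hom}(P,a)$ is a nonzero vector space in degree zero for all nonzero $a\in\mathcal B$ with class in $\Delta$.

A *slope function* is a quotient $\theta/r$ of real linear forms on the numerical Grothendieck group, with $r>0$ on $C\setminus\{0\}$.

**Example 3.4.** The modules over a finite-dimensional algebra $A$ of global dimension at most two form an admissible category, with $P=A$.

Gieseker semistable torsion-free sheaves with fixed reduced Hilbert polynomial, together with zero, form an admissible category on a smooth projective curve, surface or Fano threefold. One takes $P=\mathcal O(-m)$ for $m\gg0$; see [HL] for boundedness and projectivity. On a Fano threefold, $\operatorname{Ext}^3(a,b)=\operatorname{Hom}(b,a\otimes K)^*$ vanishes by semistability.

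On surfaces one may also use twisted Gieseker stability. By [MW], a change of polarization then factors into finitely many steps, each of which subdivides such a category by a slope function.

Fix an admissible $\mathcal B$ and a finite closed $\Delta$. A *target* is a linear stack $\mathcal N$ with a morphism $j$ to it from an open linear substack of $\mathcal M_{\mathcal B}$ that contains $\mathcal M_\alpha$ for all $\alpha\in\Delta$. We allow this substack to be shrunk. Morphisms of targets are required to commute with $j$.

A framing $W$ of a target is *good* if $j^*W\cong R\mathrm{Hom}(P,-)$ for some $P$ as in (4). For example, let $\mathcal M^P\subset\mathcal M_{\mathcal B}$ be the open substack on which $R\mathrm{Hom}(P,-)$ is concentrated in degree zero. It is a target with a good framing. The stack $\mathcal M_{\mathcal D}$ is a target as well, but in general it has no good framing.

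### 3.3 Stable flagged objects

For the rest of Section 3, fix a target with a list $\mathbf W$ of one or two good framings. Write $\Lambda$ for the disjoint union of their label sets.

A *flagged object* is an object of $\mathcal B$ with class $\alpha\in\Delta\setminus\{0\}$, together with a flag in each framing, such that $\dim G_i\leqslant1$ for all $i$. Its *type* is $\gamma=(\alpha,I)$, where $I=\{i\mid G_i\neq0\}$. By (4), the set $I$ is nonempty. There are finitely many types, and we call two types *disjoint* if their label sets are disjoint. The framings are exact, so a proper nonzero subobject and its quotient inherit flags. Their types are disjoint and add up to $\gamma$.

The flagged objects of type $\gamma$ form a flag bundle $\mathcal F_\gamma\to\mathcal M_\alpha$. It is quasi-smooth by (2), and its tangent complex has class $-\mathcal E^{\mathbf W}(x,x)$.

A *parameter* $\zeta=(\theta,r,\lambda)$ consists of real linear forms $\theta,r$ on the span of $\Delta$, with $r>0$ on $\Delta\setminus\{0\}$, and real numbers $\lambda_i$ that strictly decrease along the labels of each framing. Put
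$$\mu(\alpha,I)=\frac{\theta(\alpha)+\sum_{i\in I}\lambda_i}{r(\alpha)}.$$
A flagged object $x$ is *semistable* if $\mu(b)\leqslant\mu(x)$ for all proper nonzero subobjects $b$. It is *stable* if these inequalities are strict. Call $\zeta$ *generic* if disjoint types have different slopes. In that case, semistable objects are stable.

If $x$ is semistable and $\mu(b)=\mu(x)$, then $b$ and $x/b$ are semistable. Conversely, a sum $x_1\oplus x_2$ of semistable objects of equal slope is semistable. To see this, let $b\subset x_1\oplus x_2$. The flag that $b/(b\cap x_1)$ inherits from $b$ is contained, step by step, in the one that it inherits from $x_2$. Enlarging the steps of a flag can only increase the slope.

We need geometric invariant theory relative to a good moduli space. A *filtration* of a point of a stack is a map from $[\mathbb A^1/\mathbb G_m]$ that sends $1$ to this point. The image of $0$ is its *limit*. Our sign convention is that a line bundle has non-negative weight at the limit if it has a section that is nonzero at the point.

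**Lemma 3.5.** *Let $\mathcal X$ be a stack of finite type with affine diagonal and projective good moduli space. Let $\mathcal Y\to\mathcal X$ be projective, with relatively ample line bundle $\mathcal L$. The points of $\mathcal Y$ at which $\mathcal L$ has non-negative weight for every filtration form an open substack $\mathcal Y^{\rm ss}$ with a projective good moduli space. If the stabilizers in $\mathcal Y^{\rm ss}$ are connected and none contains $\mathbb G_m$, then $\mathcal Y^{\rm ss}$ is a projective scheme.*

*Proof.* Let $X$ be the good moduli space of $\mathcal X$. Consider the locus where some section of a positive power of $\mathcal L$, defined locally over $X$, is nonzero. Its good moduli space is the relative $\operatorname{Proj}$ of the algebra of such sections [Al, Section 11]. Étale locally on $X$, we have $\mathcal X=[\operatorname{Spec}A/G]$ with $G$ reductive [AHR]. There the relative Hilbert–Mumford criterion [GHH] identifies this locus with $\mathcal Y^{\rm ss}$.

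Closed points of $\mathcal Y^{\rm ss}$ have reductive stabilizers, which under the last assumption are finite. By semicontinuity all stabilizers are then finite, and hence trivial. ∎

**Proposition 3.6.** *For every parameter, the semistable locus $\mathcal F^{\rm ss}_\gamma$ is open and has a projective good moduli space. Suppose that all its objects are stable, and let $i\in I$. Then the stack $M_\gamma$ of semistable objects with a trivialization of $G_i$ is a quasi-smooth derived scheme with projective truncation.*

*Proof.* The linear form $\omega=\theta+\lambda-\mu(\gamma)r$ vanishes on $\gamma$. Semistability means that $\omega\leqslant0$ on subobjects. We may replace $\omega$ by an integral form that has the same signs on all types and whose values $\omega_i$ on the labels still decrease strictly. The Euler form $\chi$ is nondegenerate. So, after scaling, the restriction of $\omega$ to the span of $\Delta$ is $\chi(Q,-)$ for some $Q\in\mathcal D$. The line bundle
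$$\mathcal L=\det R\mathrm{Hom}(Q,a)^{-1}\otimes\bigotimes_iG_i^{-\omega_i}$$
on $\mathcal F_\gamma$ is relatively ample over $\mathcal M_\alpha$.

By the Rees construction, a filtration of $x$ is a finite decreasing chain $(b_k)_{k\in\mathbb Z}$ of subobjects. Its limit is $\bigoplus_kb_k/b_{k+1}$ with the induced flags, the $k$-th summand having weight $k$. As in King's computation [Ki], the weight of $\mathcal L$ is
$$-\sum_kk\,\omega(b_k/b_{k+1})=-\sum_k\omega(b_k).$$
So Lemma 3.5 proves the first claim.

The line bundle $G_i$ has weight one, which gives $\mathcal F_\gamma^{\rm ss}\cong M_\gamma\times B\mathbb G_m$. The automorphisms of $x$ that act trivially on some chosen lines $G_i$ form an open subset of an affine subspace of $\operatorname{End}(x)$, so they form a connected group. A copy of $\mathbb G_m$ in a stabilizer of $M_\gamma$ would decompose $x$, contradicting stability. Now apply the last part of Lemma 3.5. ∎

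Let $m_\gamma\in\mathfrak g^{\mathbf W}$ be the pushforward of $[M_\gamma]^{\rm vir}$. By (2.1), it does not depend on $i$.

### 3.4 The master space

Fix $\theta$ and $r$. Two disjoint types $(\alpha_1,I_1)$ and $(\alpha_2,I_2)$ have equal slopes on the affine hyperplane
$$\frac1{r(\alpha_1)}\sum_{i\in I_1}\lambda_i-\frac1{r(\alpha_2)}\sum_{i\in I_2}\lambda_i=\text{const}.$$
The hyperplane determines the unordered pair $\{I_1,I_2\}$, since these are the sets on which the coefficients are positive and negative.

Let $\zeta_0$ lie on exactly one of these hyperplanes. Let $\mathcal P$ be the set of pairs of types $(\gamma_1,\gamma_2)$ with label sets $I_1,I_2$ and equal slopes at $\zeta_0$. No other disjoint types have equal slopes at $\zeta_0$. Choose generic parameters $\zeta_\pm$ close to $\zeta_0$, on opposite sides, such that $\mu(\gamma_1)>\mu(\gamma_2)$ at $\zeta_+$ for all pairs in $\mathcal P$.

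If a type is not the sum of a pair in $\mathcal P$, then its $\zeta_0$-semistable objects are stable, and they are the same for $\zeta_0$ and $\zeta_\pm$. This applies in particular to $\gamma_1$ and $\gamma_2$.

**Theorem 3.7.** *For every type $\gamma$, the classes $m^\pm_\gamma$ for $\zeta_\pm$ satisfy*
$$m^+_\gamma-m_\gamma^-+\sum_{\substack{(\gamma_1,\gamma_2)\in\mathcal P\\ \gamma_1+\gamma_2=\gamma}}[m_{\gamma_1},m_{\gamma_2}]=0 .$$

*Proof.* We may assume that the sum is nonempty. Choose $i_1\in I_1$ and $i_2\in I_2$. Let $\mathcal X$ be the stack of $\zeta_0$-semistable objects of type $\gamma$ with a trivialization of $G_{i_2}$, and put $K=G_{i_1}$. The stack $\mathcal X$ has a projective good moduli space by Proposition 3.6.

*Step 1: filtrations.* The limit of a nontrivial filtration in $\mathcal X$ is semistable, so its graded pieces have equal slopes. It is therefore $x_1\oplus x_2$, with types forming a pair in $\mathcal P$. The summand $x_2$ has weight zero. The summand $x_1$, and with it $K$, has a weight $k\neq0$. We have $k>0$ if $x_1$ is the subobject and $k<0$ if $x_2$ is. Conversely, every subobject with the same slope as $x$ gives such a filtration.

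It follows that $x\in\mathcal X$ is $\zeta_+$-stable exactly when it has no filtration with $k>0$. It is $\zeta_-$-stable exactly when it has none with $k<0$.

*Step 2: the master space.* Let $\mathcal Y\to\mathcal X$ be the bundle of lines $[s:t]$ in $K\oplus\mathcal O$. The relatively ample bundle $\mathcal L=\mathcal O(2)\otimes K$ restricts to $K$ on $\{s=0\}$ and to $K^{-1}$ on $\{t=0\}$. A point with $st\neq0$ has its limit in $\{s=0\}$ if $k>0$, and in $\{t=0\}$ if $k<0$. In both cases $\mathcal L$ has weight $|k|$. By Step 1, the semistable locus $\mathbb M=\mathcal Y^{\rm ss}$ is the union of three pieces:
$$\{st\neq0\},\qquad M^+_\gamma\subset\{t=0\},\qquad M_\gamma^-\subset\{s=0\}.$$

At a point with $st\neq0$, the stabilizer consists of the automorphisms of $x$ that act trivially on $G_{i_1}$ and $G_{i_2}$. It is connected. It contains no $\mathbb G_m$, because every decomposition of $x$ separates $i_1$ from $i_2$. So the truncation of $\mathbb M$ is a projective scheme by Lemma 3.5, and $\mathbb M$ is quasi-smooth because it is smooth over $\mathcal X$.

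Let $\mathbb G_m$ act by scaling one coordinate, so that $[\mathbb M/\mathbb G_m]$ is open in $\mathbb P(K\oplus L)$ over $\mathcal X\times B\mathbb G_m$. The $\operatorname{Proj}$ construction provides a linearized ample line bundle. Let $f$ be the composite $[\mathbb M/\mathbb G_m]\to\mathcal X\to\mathcal N^{\mathbf W}$.

*Step 3: fixed loci.* The loci $M_\gamma^+$ and $M_\gamma^-$ are fixed, with normal bundles $LK^{-1}$ and $KL^{-1}$. On them, $f$ is independent of the factor $B\mathbb G_m$.

The quotient of $\{st\neq0\}$ by $\mathbb G_m$ is $\mathcal X$, with $L\cong K$. The isotropy group in $\mathbb G_m$ of a point is therefore the image of a connected group acting on the line $K$. So it is trivial or all of $\mathbb G_m$.

A fixed family in $\{st\neq0\}$ is a family of graded flagged objects in which $G_{i_1}$ has weight one, $G_{i_2}$ has weight zero, and both are trivialized. By Step 1 there are exactly two graded pieces. Hence the derived fixed locus in $\{st\ne0\}$ is the disjoint union of the products $M_{\gamma_1}\times M_{\gamma_2}$. On each of them we have $f=(L\otimes x_1)\oplus x_2$. The moving part of the tangent complex has weights $\pm1$ and class
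$$\nu=-L\,\mathcal E^{\mathbf W}(x_2,x_1)-L^{-1}\mathcal E^{\mathbf W}(x_1,x_2).$$
Thus $e(\nu)^{-1}=\kappa^{\mathbf W}_{12}(z)$.

*Step 4: residues.* By Lemma 2.3, the series
$$f_*\frac{[M_\gamma^+]^{\rm vir}}{F(z,\iota e(K))}+f_*\frac{[M_\gamma^-]^{\rm vir}}{F(\iota z,e(K))}+\sum Y\bigl([M_{\gamma_1}]^{\rm vir},z\bigr)[M_{\gamma_2}]^{\rm vir}$$
has no pole, so its $F$-residue vanishes. By (1.1), the reciprocals of the two denominators have $F$-residues $1$ and $-1$. This is the claimed identity. ∎

### 3.5 Ordered products

Let $U^{\mathbf W}$ be the tensor algebra on the even part of $\mathfrak g^{\mathbf W}$, modulo the elements $uv-vu-[u,v]$ and all products with a repeated label. It acts on $V^{\mathbf W}$ through $\operatorname{ad}$. Adjoin formal variables $q^\alpha$ with $q^\alpha q^\beta=q^{\alpha+\beta}$ and $q^\alpha=0$ for $\alpha\notin\Delta$. For a generic parameter, define
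$$\Pi^{\mathbf W}=\prod_{\gamma=(\alpha,I)}(1+q^\alpha m_\gamma),$$
ordered by decreasing slope. Types of equal slope share a label, so their order does not matter.

Each factor acts on $V^{\mathbf W}$ as an automorphism. Indeed, $\partial=\operatorname{ad}(m_\gamma)$ is a derivation by Proposition 2.2, and $Y(\partial u,z)\partial v=0$ because it has a repeated label. Hence $\Pi^{\mathbf W}$ acts as an automorphism.

**Theorem 3.8.** *The element $\Pi^{\mathbf W}$ is the same for all generic parameters.*

*Proof.* First fix $\theta$ and $r$. The allowed $\lambda$ form a convex open set, so it suffices to compare $\zeta_+$ and $\zeta_-$ as in Section 3.4.

Expand $\Pi^{\mathbf W}$ as a sum over sequences of pairwise disjoint types of decreasing slope. At $\zeta_0$, such a sequence has at most one tie. The tie is between adjacent terms that form a pair in $\mathcal P$. Merge this pair into its sum, which has the same slope at $\zeta_0$. Then both products become sums, over sequences of strictly decreasing $\zeta_0$-slope, of products of the elements
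$$q^\alpha\Bigl(m^+_\gamma+\sum m_{\gamma_1}m_{\gamma_2}\Bigr)\quad\text{for }\zeta_+,\qquad q^\alpha\Bigl(m_\gamma^-+\sum m_{\gamma_2}m_{\gamma_1}\Bigr)\quad\text{for }\zeta_-.$$
These elements are equal by Theorem 3.7.

So $\Pi^{\mathbf W}$ depends only on $(\theta,r)$. A small perturbation of a generic parameter changes neither the stable objects nor the order of disjoint types. Hence $\Pi^{\mathbf W}$ is a locally constant function of $(\theta,r)$, and these pairs form a convex set. ∎

**Corollary 3.9.** *For two good framings $W$ and $W'$, we have $\pi'^!\Pi^W=\Pi^{W,W'}=\pi^!\Pi^{W'}$.*

*Proof.* Extend a generic parameter for $W$ by very small weights on $\Lambda'$. The stability of a doubly flagged object and the order of disjoint types then depend only on the flag in $W$. So $M_{(\alpha,I\sqcup I')}$ is the bundle of full flags in $W'$ over $M_{(\alpha,I)}$, and
$$\pi'^!m_{(\alpha,I)}=\sum_{I'}m_{(\alpha,I\sqcup I')}.$$
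For this parameter, the first equality now follows from Proposition 3.1. The second follows in the same way for a parameter with very small weights on $\Lambda$. By Theorem 3.8, the two parameters give the same element $\Pi^{W,W'}$. ∎

## 4 Wall-crossing automorphisms

### 4.1 Construction

**Theorem 4.1.** *There is a unique way to assign to each target $\mathcal N$ an automorphism $T=\sum_{\alpha\in\Delta}q^\alpha T_\alpha$ of $V=E_*(\mathcal N)$ with the following two properties. It commutes with morphisms of targets. For every good framing $W$ and every $v\in V$, it satisfies*
$$\pi^!(Tv)=\Pi^W\pi^!v\tag{4.1}$$
*once the label set is large enough.*

*Proof.* Suppose first that $\mathcal N$ has a good framing. Let $W$ and $W'$ be good framings, possibly equal. Choose their label sets so large that Lemma 3.2 applies to all components obtained from the support of $v$ by adding a class in $\Delta$. By Proposition 3.1 and Corollary 3.9,
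$$\pi'^!\bigl(\Pi^W\pi^!v\bigr)=\Pi^{W,W'}\pi'^!\pi^!v=\pi^!\bigl(\Pi^{W'}\pi'^!v\bigr).$$
Lemma 3.2 gives a unique $Tv$ that satisfies (4.1) for both $W$ and $W'$. In particular, $Tv$ does not depend on the framing or on the label set.

The maps $\pi^!$ and $\Pi^W$ are homomorphisms, and $\pi^!$ is injective on any given finite set of components once there are enough labels. Hence $T$ is a homomorphism. It is invertible because $T_0=\operatorname{id}$.

Let $g\colon\mathcal N_1\to\mathcal N_2$ be a morphism of targets that have good framings. A good framing of $\mathcal N_2$ pulls back to one of $\mathcal N_1$. For these two framings, $g_*$ commutes with $\pi^!$ and preserves the classes $m_\gamma$. Thus $g_*T=Tg_*$.

Now let $\mathcal N$ be any target. Choose $P$ as in Definition 3.3(4), and let $\mathcal M^\circ$ be the intersection of $\mathcal M^P$ with the domain of $j$. Put $\mathcal N'=\mathcal M^\circ\times\mathcal N$, and pull back $\mathcal E$ along
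$$\Sigma\colon\mathcal N'\to\mathcal N,\qquad(a,y)\mapsto j(a)\oplus y.$$
Then $\mathcal N'$ is a target via $a\mapsto(a,0)$. The first factor provides a good framing, so $\mathcal N'$ has an automorphism $T'$. The map $\Sigma$ is a morphism of targets, with the section $s(y)=(0,y)$. Naturality therefore forces the definition $T=\Sigma_*T's_*$.

We claim that
$$T\Sigma_*=\Sigma_*T'.\tag{4.2}$$
To see this, consider $\mathcal N''=\mathcal M^\circ\times\mathcal N'$ with its automorphism $T''$. There are two morphisms of targets $\mathcal N''\to\mathcal N'$,
$$g_1(a,b,y)=(a\oplus b,y),\qquad g_2(a,b,y)=(a,j(b)\oplus y),$$
and $\Sigma g_1=\Sigma g_2$. Given $u\in E_*(\mathcal N')$, let $u''$ be its image under $(b,y)\mapsto(0,b,y)$. Then $g_{1*}u''=u$ and $g_{2*}u''=s_*\Sigma_*u$. Hence
$$\Sigma_*T'u=\Sigma_*g_{1*}T''u''=\Sigma_*g_{2*}T''u''=\Sigma_*T's_*\Sigma_*u,$$
which is (4.2).

Since $\Sigma_*$ is a surjective homomorphism, (4.2) shows that $T$ is an automorphism. The remaining claims follow from (4.2) and the naturality already proven. Shrinking $\mathcal M^\circ$ does not change $T$, so $T$ is independent of $P$. A morphism $g$ of targets commutes with $T$, because $\operatorname{id}\times g$ commutes with $T'$. If $\mathcal N$ has a good framing, the two definitions agree, by naturality for $\Sigma$. ∎

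The construction is compatible with enlarging $\Delta$ and with maps of complex oriented ring spectra. For the target $\mathcal M_{\mathcal D}$, it defines the automorphism $T_{\mathcal B}$ of the introduction.

### 4.2 The wall-crossing formula

**Theorem 4.2.** *Parts* (a) *and* (b) *of the main theorem hold for every target.*

*Proof.* By (4.2), we may assume that the target has a good framing $W$.

(a) The class $\alpha$ is not a sum of two nonzero classes, so the coefficient of $q^\alpha$ in $\Pi^W$ is $\sum_Im_{(\alpha,I)}$. Every flagged object of class $\alpha$ is stable. Thus $M_{(\alpha,I)}$ is the full flag bundle over $M_\alpha$. Its map to $\mathcal N^W$ differs from the one given by the universal family by a line bundle. By (2.1), the coefficient equals $\pi^![M_\alpha]^{\rm vir}$. Now (4.1) and Proposition 3.1 give $T_\alpha=\operatorname{ad}[M_\alpha]^{\rm vir}$.

(b) Let $\theta/r$ be the slope function. The category $\mathcal B_t$, which by convention includes zero, is closed under kernels, cokernels and extensions. It satisfies condition (1) of Definition 3.3 by the first part of the proof of Proposition 3.6, applied without flags. It inherits the other conditions from $\mathcal B$.

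Choose a very small $\lambda$ such that $(0,r,\lambda)$ is generic. Then $(\theta,r,\lambda)$ is generic. It orders types first by $\theta/r$, and then as $(0,r,\lambda)$ does. A flagged object is therefore stable for $(\theta,r,\lambda)$ exactly when it lies in some $\mathcal B_t$ and is stable there for $(0,r,\lambda)$. Grouping the factors by $t$ gives
$$\Pi^W_{\mathcal B}=\prod_t\Pi^W_{\mathcal B_t}.\tag{4.3}$$
By Theorem 3.8, these products may be used in (4.1). Since $\pi^!$ is injective, we obtain $T_{\mathcal B}=\prod_tT_{\mathcal B_t}$. ∎

The map $\operatorname{ad}$ may have a kernel, but we can recover the virtual classes by enlarging the target. Suppose that $\chi(Q,\alpha)=1$ for some $Q\in\mathcal D$. Give $\mathcal M_{\mathcal D}\times\mathrm{Vect}$ the class
$$\mathcal E\bigl((y,U),(y',U')\bigr)=R\mathrm{Hom}(y,y')-U^\vee\otimes R\mathrm{Hom}(Q,y').$$
It is a target via $a\mapsto(a,0)$. Let $v_\infty$ be the class of the point $(0,\mathbb C)$, and let $\operatorname{pr}$ be the projection to $\mathcal M_{\mathcal D}$. On the components of class $\alpha$, put
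$$c=\operatorname{Res}^Fe\bigl(L\otimes R\mathrm{Hom}(Q,y)\bigr)^{-1}.$$
By (1.1), this class is $B\mathbb G_m$-invariant and equals $1$ at each point. So it acts invertibly on that part of $\mathfrak g$.

For a slope function $\mu$, write $T_\beta^\mu$ for the coefficient of $q^\beta$ in the factor of slope $\mu(\beta)$.

**Corollary 4.3.** *Let $\mu$ and $\mu'$ be slope functions on $\mathcal B$. Suppose that $\chi(Q,\alpha)=1$ and that all $\mu'$-semistable objects of class $\alpha$ are stable. Then the virtual class of their moduli space is given in $\mathfrak g$ by*
$$[M^{\mu'}_\alpha]^{\rm vir}=\sum_{\alpha_1+\dots+\alpha_l=\alpha}S(\alpha_1,\dots,\alpha_l)\,\operatorname{pr}_*\bigl(T^\mu_{\alpha_1}\cdots T^\mu_{\alpha_l}v_\infty\bigr)\cap c^{-1}.$$
*The coefficients $S$ are integers that are independent of $E$. They are obtained by solving the formal identity between the ordered products for $\mu$ and $\mu'$.*

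*Proof.* By (b), the two ordered products agree. The coefficient of $q^\alpha$ in the product for $\mu'$ is $T_\alpha^{\mu'}$ plus monomials in smaller classes. Induction gives
$$T^{\mu'}_\alpha=\sum S(\alpha_1,\dots,\alpha_l)\,T^\mu_{\alpha_1}\cdots T^\mu_{\alpha_l}$$
with integers $S$. The line bundle $\det R\mathrm{Hom}(Q,-)$ has weight one, so a universal family exists and $T_\alpha^{\mu'}=\operatorname{ad}[M_\alpha^{\mu'}]^{\rm vir}$. Finally, for $u$ of class $\alpha$,
$$\operatorname{pr}_*\operatorname{ad}(u)v_\infty=\operatorname{Res}^F\mathcal S(z)\Bigl(u\cap e\bigl(L\otimes R\mathrm{Hom}(Q,y)\bigr)^{-1}\Bigr),$$
and this equals $u\cap c$ in $\mathfrak g$. ∎

### 4.3 Rational invariants

Let $W=R\mathrm{Hom}(P,-)$, and write $d(\alpha)$ for its rank on $\mathcal M_\alpha$. Let $J_\alpha$ be the moduli space of pairs $(a,\ell)$, where $a$ has class $\alpha$ and $\ell\subset W(a)$ is a trivialized line that does not lie in $W(b)$ for any proper subobject $b$. Let $\rho\colon J_\alpha\to\mathcal M_\alpha$ be the forgetful map, and put $\tau_\rho=\operatorname{Hom}(\ell,W/\ell)$.

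**Theorem 4.4.** *Suppose that $\mathbb Q\subset R$. There is a canonical element $\varepsilon_{\mathcal B}=\sum_\alpha q^\alpha\varepsilon_\alpha$ with coefficients in $\mathfrak g$ such that $T_{\mathcal B}=\exp\operatorname{ad}(\varepsilon_{\mathcal B})$. For every slope function, $\varepsilon_{\mathcal B}$ is the Baker–Campbell–Hausdorff product of the $\varepsilon_{\mathcal B_t}$ in order of decreasing $t$. For $E=H\mathbb Q$, we have*
$$\rho_*\bigl([J_\alpha]^{\rm vir}\cap e(\tau_\rho)\bigr)=\sum_{\alpha_1+\dots+\alpha_l=\alpha}\frac{(-1)^{l-1}d(\alpha_1)}{l!}\bigl[\dots[\varepsilon_{\alpha_1},\varepsilon_{\alpha_2}],\dots,\varepsilon_{\alpha_l}\bigr].\tag{4.4}$$

Equation (4.4) is the recursion that defines the invariants in [J, Theorem 5.7]. So the $\varepsilon_\alpha$ are Joyce's invariants whenever both are defined, and the theorem also gives a new proof of his wall-crossing formula in this setting.

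*Proof.* Work with the target $\mathcal M^P$, and form $U^W$ over $\mathbb Q$. The even part of $\mathfrak g^W$ embeds in $U^W$ by the Poincaré–Birkhoff–Witt theorem. Since $1+q^\alpha m_\gamma=\exp(q^\alpha m_\gamma)$, the coefficients of $\log\Pi^W$ lie in $\mathfrak g^W$.

By Corollary 3.9 and the last part of Lemma 3.2, there is a unique $\varepsilon_{\mathcal B}$ with $\pi^!\varepsilon_{\mathcal B}=\log\Pi^W$, and it is independent of the framing. Push it forward to the other targets. The formula for $T_{\mathcal B}$ follows from (4.1) and (4.2), and the product formula follows from (4.3).

To prove (4.4), take $\theta=0$ and let $\lambda_1$ be much larger than all other $|\lambda_i|$. Types containing the label $1$ then come first. For such a type, a flagged object is stable exactly when the line $U_1$ lies in no proper subobject. So $M_{(\alpha,I)}$ is the bundle of full flags in $W/\ell$ over $J_\alpha$. Thus
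$$\Pi^W=(1+\hat J)\,\Pi_0,\qquad \hat J=\sum_{1\in I}q^\alpha m_{(\alpha,I)},$$
where $\Pi_0$ does not involve the label $1$. Write $\pi^!\varepsilon_{\mathcal B}=\xi_0+\xi_1$, where $\xi_1$ is the part that involves this label. Then $\Pi_0=\exp\xi_0$, and terms quadratic in $\xi_1$ vanish. The formula for the derivative of the exponential gives
$$\hat J=\sum_{l\geqslant1}\frac1{l!}\operatorname{ad}(\xi_0)^{l-1}\xi_1.\tag{4.5}$$

Introduce commuting variables $s_1,\dots,s_n$ of square zero. Following [GJT], define
$$\Xi(u)=\pi_{I*}\bigl(u\cap e(\tau_\pi)\bigr)\prod_{i\in I}s_i$$
for $u$ with label set $I$. The pullback of $\tau_\pi$ along $(L\otimes x_1)\oplus x_2$ is $\tau_\pi(x_1)+\tau_\pi(x_2)+\nu$. Hence (3.1) shows that $\Xi$ preserves brackets.

In ordinary homology, integrating $e(\tau_\pi)$ over full flags in a bundle of rank $d$ gives $d!$. With $s=s_2+\dots+s_n$, we find
$$\Xi\xi_0=\sum_\beta q^\beta s^{d(\beta)}\varepsilon_\beta,\qquad\Xi\xi_1=\sum_\beta q^\beta d(\beta)\,s_1s^{d(\beta)-1}\varepsilon_\beta,$$
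$$\Xi\hat J=\sum_\alpha q^\alpha s_1s^{d(\alpha)-1}\rho_*\bigl([J_\alpha]^{\rm vir}\cap e(\tau_\rho)\bigr).$$
Apply $\Xi$ to (4.5) and compare the coefficients of $q^\alpha s_1s^{d(\alpha)-1}$, taking $n\geqslant d(\alpha)$. This is (4.4). ∎

This proves part (c) and completes the proof of the main theorem.

### 4.4 Examples: divided powers and congruences

**Example 4.5.** Take the Kronecker quiver and $E=H\mathbb Z$. Let $u$ and $v$ be the classes of the simple representations at the sink and at the source. For one slope function, only powers of a single simple representation are semistable. For the opposite one, the moduli space with dimension two at the sink and one at the source is a point.

We have $[u,u]=0$ and $[u,v]=[\mathbb P^1]$. If $h$ is the hyperplane class, then
$$[u,[u,v]]=\operatorname{Res}_{z=0}\,[\mathbb P^1]\cap\frac{(z-h)(h-z)}{z^2}=2\,[\mathrm{pt}].$$
So every Lie monomial in $u,u,v$ vanishes modulo $2$, whereas the class of the point does not. No wall-crossing formula over $\mathbb F_2$ can therefore be written with brackets alone.

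The missing operation is provided by the automorphism of the category generated by the simple representation at the sink. Its invariants $\varepsilon_k$ vanish for $k\geqslant2$, since they have negative degree. The automorphism is thus the integral operator $\exp(q\operatorname{ad}u)$, and $[\mathrm{pt}]=T_2v$.

In general, Joyce's invariants have denominators, and the main theorem controls them. Let $p$ be a prime, and let $V_{(p)}$ be $H_*(\mathcal M_{\mathcal D};\mathbb Z_{(p)})$ modulo torsion.

**Corollary 4.6.** *Suppose that $C=\mathbb N\alpha$, and let $m$ be a power of $p$. Then $m\operatorname{ad}(\varepsilon_{m\alpha})$ preserves $V_{(p)}$, and*
$$m\operatorname{ad}(\varepsilon_{m\alpha})\equiv\operatorname{ad}(\varepsilon_\alpha)^m\pmod p.$$

*Proof.* By naturality in $E$, all $T_{k\alpha}$ preserve $V_{(p)}$. Taking the logarithm of $T_{\mathcal B}$ gives
$$m\operatorname{ad}(\varepsilon_{m\alpha})=\sum_{l=1}^m(-1)^{l-1}\frac ml\sum_{\substack{k_1+\dots+k_l=m\\ k_i\geqslant1}}T_{k_1\alpha}\cdots T_{k_l\alpha}.$$
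For $l<m$, we have $m/l\in p\mathbb Z_{(p)}$. The term with $l=m$ is $(-1)^{m-1}\operatorname{ad}(\varepsilon_\alpha)^m$, and $(-1)^{m-1}\equiv1\pmod p$. ∎

For example, consider semistable bundles of degree zero on a smooth projective curve. Then $\varepsilon_\alpha$ is the fundamental class of the Jacobian. Modulo $p$, the action of $p$ times Joyce's invariant in rank $p$ is the $p$-th power of the action of the Jacobian.

**Remark 4.7.** The automorphism $T_{\mathcal B}$ does not depend on the framing, but our construction needs one. In view of [KM], one may ask whether condition (4) of Definition 3.3 can be dropped.

## References

[Al] Alper J., Good moduli spaces for Artin stacks, *Ann. Inst. Fourier* **63** (2013).

[AHR] Alper J., Hall J., Rydh D., A Luna étale slice theorem for algebraic stacks, *Ann. of Math.* **191** (2020).

[Bl] Blanc A., Topological K-theory of complex noncommutative spaces, *Compos. Math.* **152** (2016).

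[Bo] Borcherds R.E., The fake monster formal group, *Duke Math. J.* **100** (1999), arXiv:math/9805123.

[CKL] Chang H.-L., Kiem Y.-H., Li J., Torus localization and wall crossing for cosection localized virtual cycles, *Adv. Math.* **308** (2017), arXiv:1502.00078.

[GHH] Gulbrandsen M.G., Halle L.H., Hulek K., A relative Hilbert–Mumford criterion, *Manuscripta Math.* **148** (2015), arXiv:1404.7267.

[GJT] Gross J., Joyce D., Tanaka Y., Universal structures in $\mathbb C$-linear enumerative invariant theories, *SIGMA* **18** (2022), arXiv:2005.05637.

[GPS] Gross M., Pandharipande R., Siebert B., The tropical vertex, *Duke Math. J.* **153** (2010).

[GU] Gross J., Upmeier M., Vertex $F$-algebra structures on the complex oriented homology of H-spaces, *J. Pure Appl. Algebra* **226** (2022), arXiv:2109.15131.

[HL] Huybrechts D., Lehn M., *The geometry of moduli spaces of sheaves*, 2nd ed., Cambridge University Press, 2010.

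[J] Joyce D., Enumerative invariants and wall-crossing formulae in abelian categories, arXiv:2111.04694.

[Ki] King A.D., Moduli of representations of finite-dimensional algebras, *Quart. J. Math.* **45** (1994).

[KM] Karpov I., Moreira M., Generalized $K$-theoretic invariants and wall-crossing via non-abelian localization, arXiv:2512.22360.

[KP] Kiem Y.-H., Park H., Virtual intersection theories, *Adv. Math.* **388** (2021), arXiv:1908.03340.

[KS] Kontsevich M., Soibelman Y., Stability structures, motivic Donaldson–Thomas invariants and cluster transformations, arXiv:0811.2435.

[Li] Li H., Vertex $F$-algebras and their $\phi$-coordinated modules, *J. Pure Appl. Algebra* **215** (2011).

[Liu] Liu H., Equivariant K-theoretic enumerative invariants and wall-crossing formulae in abelian categories, arXiv:2207.13546.

[LM] Levine M., Morel F., *Algebraic cobordism*, Springer, 2007.

[Mo] Mochizuki T., *Donaldson type invariants for algebraic surfaces*, Lecture Notes in Math. 1972, Springer, 2009.

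[MW] Matsuki K., Wentworth R., Mumford–Thaddeus principle on the moduli space of vector bundles on an algebraic surface, *Internat. J. Math.* **8** (1997).

[Sh] Shen J., Cobordism invariants of the moduli space of stable pairs, *J. Lond. Math. Soc.* **94** (2016).

[Th] Thaddeus M., Geometric invariant theory and flips, *J. Amer. Math. Soc.* **9** (1996).

[TV] Toën B., Vaquié M., Moduli of objects in dg-categories, *Ann. Sci. École Norm. Sup.* **40** (2007).

[U] Upmeier M., Vertex $F$-algebras and their associated Lie algebra, *SIGMA* **22** (2026), 004, arXiv:2503.21390.
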